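\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=2.2cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\RCD}{\mathsf{RCD}}
\newcommand{\me}{\mathsf{m}}
\newcommand{\dist}{\mathsf{d}}
\newcommand{\heat}{\mathsf{h}}
\newcommand{\Heat}{\mathsf{H}}
\newcommand{\Test}{\mathrm{Test}}
\newcommand{\TestV}{\mathrm{TestV}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\diver}{\operatorname{div}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cA}{\mathcal{A}}
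\newcommand{\eps}{\varepsilon}

\title[Density in $W^{2,2}$ on non-collapsed spaces]{Density of test functions in $W^{2,2}$ and convergence of the Hodge spectrum on non-collapsed spaces with Ricci curvature bounded below}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a second order Meyers--Serrin theorem on non-collapsed $\RCD(K,n)$ spaces without boundary, hence on every non-collapsed limit of complete manifolds with Ricci curvature bounded below: test functions are dense in $W^{2,2}$, and test vector fields are dense in $W^{1,2}_C$. The main tool is a regularity lemma, according to which solutions of the Hodge--Laplace equation on $1$-forms are H\"older continuous modulo gradients. In the second part of the paper we deduce that the eigenvalues and eigenforms of the Hodge Laplacian on $1$-forms converge along non-collapsing sequences with a lower Ricci bound. This extends the spectral convergence theorem of Cheeger and Colding from functions to $1$-forms, a result previously available under a two-sided Ricci bound.
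\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A Sobolev space can be defined by asking that weak derivatives be integrable, or by completing a class of regular functions. In Euclidean space the outcome is the same \cite{MS}. On a complete Riemannian manifold, already at order two, it depends on the curvature. Compactly supported smooth functions need not be dense in $W^{2,2}$ \cite{V}, but they are dense when the Ricci curvature is bounded below \cite{Ban}, or has at most quadratic negative part \cite{IRV}. S.~Honda, L.~Mari, M.~Rimoldi and G.~Veronelli \cite{HMRV} extended this to $W^{2,p}$ for $p\in[1,2]$. They also showed that for $p>2$ density can fail even if the sectional curvature is bounded below. Their counterexample is assembled from manifolds that converge to spaces with a dense set of sharp singular points.

These results single out $W^{2,2}$ as the second order space that goes with a lower Ricci bound. Statements that are uniform over all manifolds with such a bound, however, lead to the singular limit spaces themselves. There the density property is a local question, and the results above say nothing about it.

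Let $(X,\dist,\me)$ be a non-collapsed $\RCD(K,n)$ space, which means that $\me$ is the $n$-dimensional Hausdorff measure \cite{DPG}. Following N.~Gigli \cite{G18}, the role of smooth objects is played by
\begin{gather*}
\Test(X)\doteq\big\{f\in D(\Delta)\cap L^\infty:\ |\nabla f|\in L^\infty,\ \Delta f\in W^{1,2}\big\},\\
\TestV(X)\doteq\operatorname{span}\big\{h\nabla f:\ h,f\in\Test(X)\big\}.
\end{gather*}
A vector field $V\in L^2(TX)$ belongs to $W^{1,2}_C(TX)$ if there is a $2$-tensor $\nabla V\in L^2$ such that
\begin{equation}\label{eq_weak}
\int h\,\nabla V(\nabla f,\nabla g)=-\int\langle V,\nabla g\rangle\diver(h\nabla f)-\int h\,\Hess g\,(V,\nabla f)
\qquad\forall\, f,g,h\in\Test(X).
\end{equation}
The space $W^{2,2}(X)$ consists of the functions $f\in W^{1,2}(X)$ with weak Hessian in $L^2$, that is, with $\nabla f\in W^{1,2}_C(TX)$. The closures of $\TestV(X)$ in $W^{1,2}_C(TX)$ and of $\Test(X)$ in $W^{2,2}(X)$ are denoted by $H^{1,2}_C(TX)$ and $H^{2,2}(X)$. Both scales are needed. The Bochner inequality and most calculus rules are proved in the $H$ spaces, whereas limiting procedures produce elements of the $W$ spaces. This leaves the following problem, which goes back to \cite{G18,H18}.

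\begin{problem}\label{Pb}
On which spaces is it true that $H^{2,2}(X)=W^{2,2}(X)$ and $H^{1,2}_C(TX)=W^{1,2}_C(TX)$?
\end{problem}

\noindent\textbf{Notation.} Throughout, $n\ge2$ and, with no loss of generality, $K\le0$. We say that $X$ is \emph{without boundary} if no tangent cone of $X$ is a half-space. Vector fields are identified with $1$-forms, and $\Delta_H\ge0$ is the Hodge Laplacian on $1$-forms. Integrals are taken with respect to $\me$ unless another measure is indicated. Norms of matrices and tensors are Hilbert--Schmidt norms.

\medskip
To the best of our knowledge, the most general answer for singular limits is due to Honda \cite{H17}. It concerns non-collapsed limits of closed manifolds with a \emph{two-sided} Ricci bound. Such a limit is a $C^{1,\alpha}$ Riemannian manifold outside a closed set of codimension four \cite{CN}. Additional regularity is also available when the injectivity radius is positive, see \cite{HZ}. Our main result assumes neither.

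\begin{theorem}\label{th_main}
Let $X$ be a non-collapsed $\RCD(K,n)$ space without boundary. Then
\[
H^{1,2}_C(TX)=W^{1,2}_C(TX)\qquad\text{and}\qquad H^{2,2}(X)=W^{2,2}(X)=D(\Delta).
\]
More precisely, test vector fields and test functions with compact support are dense in $W^{1,2}_C(TX)$ and $W^{2,2}(X)$, respectively.
\end{theorem}

By \cite{CC1}, the theorem applies to every non-collapsed pointed Gromov--Hausdorff limit of complete manifolds with $\mathrm{Ric}\ge K$.

\begin{remark}
The hypotheses cannot simply be dropped. On $[0,\pi]\times\mathbb T^{n-1}$ the first coordinate belongs to $W^{2,2}$, while the elements of $H^{2,2}$ satisfy the Neumann condition. This well-known example is a non-collapsed space with boundary. It is also a collapsed limit of closed flat manifolds, since the interval is a limit of flat Klein bottles.
\end{remark}

\begin{remark}
In accordance with \cite{HMRV}, the exponent $2$ cannot be raised. On the flat cone of angle $2\pi/a$, $a>1$, the harmonic function $r^a\cos(a\theta)$ has Hessian of size $r^{a-2}$. Given $p>2$, test functions therefore fail to belong to $W^{2,p}$ as soon as $a$ is close to $1$.
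\end{remark}

Let us describe the difficulty. Where $n$ test functions have uniformly independent gradients, a weakly differentiable field can be expanded in this frame and approximated coefficient by coefficient. But G.~De Philippis and J.~N\'u\~nez-Zimbr\'on \cite{dePNZ} proved that gradients of harmonic functions vanish at sharp points, and these may be dense. So one has to cut off a set on which the frames degenerate. This set has codimension two, the critical value for cut-off functions in $W^{1,2}$, and we do not know whether its capacity vanishes. We avoid the question by duality, in three steps:
\begin{enumerate}
\item a field lies in $H^{1,2}_C$ if it can be integrated by parts against the forms $\eta$ produced by the Hodge heat flow;
\item the error caused by a cut-off function $\psi$ in this integration by parts only involves $|\nabla\psi|\,|d\eta|$ and $|\nabla\psi|\,|\diver\eta|$;
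\item although $\nabla\eta$ has just the critical regularity, $d\eta$ and $\diver\eta$ are better by a power of the scale, which is enough to remove a set of codimension two.
\end{enumerate}
The last step rests on the following lemma, whose constants are of interest on smooth manifolds too.

\begin{lemma}\label{lem_reg}
For each $v>0$ there are $\gamma=\gamma(n,v)\in(0,1)$ and $C=C(n,K,v)$ with the following property. Let $X$ be a non-collapsed $\RCD(K,n)$ space, and let $x\in X$ satisfy $\me(B_r(x))\ge vr^n$ for $r\le1$. Let $\eta\in D(\Delta_H)$ satisfy $|\eta|+|\Delta_H\eta|\le1$ on $B_1(x)$. Then, for $0<r\le 1/2$,
\begin{equation}\label{eq_reg}
\inf_{u\ \mathrm{harmonic\ in}\ B_r(x)}\|\eta-\nabla u\|_{L^\infty(B_r(x))}\le Cr^\gamma,
\qquad
\int_{B_r(x)}|d\eta|^2\le Cr^{n-2+2\gamma}.
\end{equation}
\end{lemma}

By \cite{dePNZ}, not even $|\eta|$ has a modulus of continuity in terms of these data. The lemma says that gradients are entirely responsible for this. Its proof combines two known devices: the summability over scales of the scale invariant energy, as in the telescope estimates of \cite{CN,CJN}, and the almost conical functions of J.~Cheeger and T.~H.~Colding \cite{CC0}. At a suitable scale $\eta$ is almost parallel and the space is almost a cone. On a cone, a parallel field is the gradient of its product with the position field.

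\medskip
In the second part of the paper we turn to spectral theory. Cheeger and Colding \cite{CC3} proved K.~Fukaya's conjecture \cite{Fuk} that, under a lower Ricci bound, the spectrum of the Laplacian on functions is continuous for the measured Gromov--Hausdorff topology. For $1$-forms on non-collapsing sequences, Honda \cite{H18} showed that eigenforms subconverge to weak solutions of the limit equation, and in \cite{H17} he obtained the convergence of the spectrum under a two-sided Ricci bound. Under a lower bound alone, the missing point is that the limits lie in the form domain of $\Delta_H$. Theorem \ref{th_main} supplies it. For compact $X$, let $\lambda_1(X)\le\lambda_2(X)\le\dots$ be the eigenvalues of $\Delta_H$, repeated according to multiplicity.

\begin{theorem}\label{th_spec}
Let $X_i$ and $X$ be compact non-collapsed $\RCD(K,n)$ spaces, with $X_i\to X$ in the Gromov--Hausdorff sense. Assume that $X$ is without boundary. Then
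\[
\lim_{i\to\infty}\lambda_k(X_i)=\lambda_k(X)\qquad\text{for each }k.
\]
Moreover, along a subsequence, orthonormal bases of eigenforms on $X_i$ converge to an orthonormal basis of eigenforms on $X$. The convergence is strong in $L^2$ for the forms, their differentials and their divergences.
\end{theorem}

\begin{corollary}\label{cor_spec}
Given $n,K,D,v,k$ and $\eps>0$, there is $\delta>0$ with the following property. If $M,M'$ are closed connected $n$-manifolds with $\mathrm{Ric}\ge K$, $\mathrm{diam}\le D$, $\mathrm{vol}\ge v$ and $\dist_{GH}(M,M')<\delta$, then $|\lambda_k(M)-\lambda_k(M')|<\eps$. For orientable $3$-manifolds the same is true of the Hodge Laplacian in every degree.
\end{corollary}

Some natural questions are not settled by our method.
\begin{itemize}
\item[-] Does density hold for tensors of higher rank, or for the domain of the exterior derivative? Our argument uses that the Bochner formula on $1$-forms only contains the Ricci curvature, and that fields in $W^{1,2}_C$ can be truncated.
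\item[-] On a non-collapsed space with boundary, is $H^{1,2}_C$ the set of fields in $W^{1,2}_C$ with divergence in $L^2$? Which collapsed spaces have the density property?
\item[-] Can $\gamma$ in Lemma \ref{lem_reg} be taken arbitrarily close to $1$? Is there an $L^p$ estimate for $d\eta$, $p>2$, with constants depending only on $n,p,K,v$?
\end{itemize}

\section{Density on spaces without boundary}

\subsection{Calculus on non-collapsed spaces}

We list the known facts that will be used. Unless otherwise stated, $X$ is a non-collapsed $\RCD(K,n)$ space, possibly with boundary. We write $\heat_t$ for its heat semigroup, and $V_K(r)$ for the volume of a ball of radius $r$ in the $n$-dimensional space form with Ricci curvature $K$.

\smallskip
\noindent\textbf{(F1)} \emph{Structure} \cite{DPG,Han}. The ratio $\me(B_r(x))/V_K(r)$ is non-increasing in $r$. Its limit $\vartheta(x)$ as $r\to0$ is at most $1$ and is lower semicontinuous in $x$. The tangent module has dimension $n$, and $\operatorname{tr}\Hess f=\Delta f$ for $f\in\Test(X)$. If $X$ is without boundary, then $\{\vartheta<1\}$ has Hausdorff dimension at most $n-2$.

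\smallskip
\noindent\textbf{(F2)} \emph{Elliptic estimates.} For $r\le1$ the Poincar\'e inequality $\fint_{B_r}|f-f_{B_r}|\le Cr\fint_{B_{2r}}|\nabla f|$ holds \cite{Raj}. With doubling, it gives the local Sobolev inequality and the De Giorgi--Moser sup bounds \cite{BM}. In particular, $\sup_{B_1}w\le C\fint_{B_2}w$ if $w\ge0$ and $\Delta w\ge-3w$ weakly in $B_2$. A function with $\Delta u=c$ in $B_{2r}$, $c\in\R$, is locally Lipschitz, and $|\nabla u|\le C(r^{-1}\sup_{B_{2r}}|u|+r|c|)$ on $B_r$ \cite{Jiang}. The heat kernel satisfies $p_t(x,y)\le C_t/\me(B_{\sqrt t}(x))$ \cite{JLZ}.

\smallskip
\noindent\textbf{(F3)} \emph{Comparison and cut-offs.} If $\rho=\dist(x,\cdot)$, then $\boldsymbol\Delta(\rho^2/2)$ is a measure and $\boldsymbol\Delta(\rho^2/2)\le(n+|K|\rho^2)\me$ \cite{G15}. For $E$ compact and $r\le1$ there is a test function $0\le\phi\le1$, equal to $1$ on $E$ and supported in $B_r(E)$, with $r|\nabla\phi|+r^2|\Delta\phi|\le C(n,K)$; see \cite[Lemma 3.1]{MN} and its proof.

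\smallskip
\noindent\textbf{(F4)} \emph{Splitting maps.} For $u=(u^1,\dots,u^n)$ let $G_u$ be the matrix $(\langle\nabla u^a,\nabla u^b\rangle)_{a,b}$. A harmonic map $u:B_r(x)\to\R^n$ is a \emph{$\delta$-splitting map} if
\[
|\nabla u|\le C(n),\qquad \fint_{B_r(x)}\big(|G_u-I|+r^2|\Hess u|^2\big)\le\delta .
\]
For each $\delta>0$ there is $\eps>0$ such that, if $\vartheta(x_0)>1-\eps$, all sufficiently small balls centered sufficiently near $x_0$ carry a $\delta$-splitting map. Indeed, by (F1) these balls and their large dilates have almost Euclidean volume. Hence they are Gromov--Hausdorff close to Euclidean balls \cite{DPG}, and the existence theorem for splitting maps applies \cite{BPS,BNS}.

\smallskip
\noindent\textbf{(F5)} \emph{Vector calculus} \cite[Sections 3.3--3.6]{G18}. Set $\cH\doteq H^{1,2}_C(TX)$ and
\[
\cE(V,W)\doteq\int\langle dV,dW\rangle+\diver V\diver W,\qquad\cE(V)\doteq\cE(V,V).
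\]
For test fields, $dV$ is the antisymmetrization of $\nabla V$ and, by (F1), $\diver V=\operatorname{tr}\nabla V$. Also $\int|\nabla V|^2\le\cE(V)-K\int|V|^2$. Consequently $\cH$ is the closure of $\TestV(X)$ for the norm $(\|V\|_{L^2}^2+\cE(V))^{1/2}$ as well, and
\begin{equation}\label{eq_pointwise}
|dV|+|\diver V|\le C(n)|\nabla V|\qquad\forall\,V\in\cH .
\end{equation}
By definition, $\Delta_H$ is the self-adjoint operator of the closed form $\cE$ on $\cH$. Its semigroup $\Heat_t=e^{-t\Delta_H}$ satisfies
\begin{equation}\label{eq_heat}
|\Heat_tV|^2\le e^{-2Kt}\,\heat_t|V|^2,\qquad \Heat_t\nabla f=\nabla\heat_tf,\qquad \diver\Heat_tW=\heat_t\diver W
\end{equation}
for $V\in L^2$, $f\in W^{1,2}$ and $W\in\cH$. Test functions are dense in $D(\Delta)$ for the graph norm, $D(\Delta)\subset H^{2,2}(X)$ continuously, and $\nabla f\in\cH$ for $f\in D(\Delta)$.

If $V\in\cH$ and $\phi\in\Lip_c(X)$, or if $V\in\cH\cap L^\infty$ and $\phi\in W^{1,2}\cap L^\infty$, then $\phi V\in\cH$ and $\nabla(\phi V)=\nabla\phi\otimes V+\phi\nabla V$. This follows by approximating $\phi$ with the test functions $\heat_t\phi$. Finally, the Bochner inequality \cite[Lemma 3.6.2]{G18} reads
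\begin{equation}\label{eq_bochner}
\int\psi\big(|\nabla V|^2+K|V|^2\big)+\int\nabla V(\nabla\psi,V)\le\cE(V,\psi V)\qquad\text{for }\ 0\le\psi\in\Lip_c(X).
\end{equation}
It is stated there for test fields, and it extends to $V\in\cH$ by continuity.

\medskip
We need an approximation result for functions whose weak gradient is merely integrable.

\begin{lemma}\label{lem_weak}
Let $h\in L^2(X)$ and $\xi\in L^1(TX)+L^2(TX)$ satisfy
\begin{equation}\label{eq_weakgrad}
\int h\diver W=-\int\langle\xi,W\rangle\qquad\forall\,W\in\TestV(X).
\end{equation}
If $\xi\in L^2$, then $h\in W^{1,2}(X)$ and $\nabla h=\xi$. If $\xi\in L^1$, then $\nabla\heat_th\to\xi$ in $L^1_\loc$ as $t\to0$.
\end{lemma}

\begin{proof}
By \eqref{eq_heat} and the density of $W^{1,2}$ in $L^2$, we have $\int\langle\nabla\heat_th,Y\rangle=-\int h\diver\Heat_tY$ for each $Y\in L^2(TX)$. If $\xi\in L^2$, then \eqref{eq_weakgrad} extends to $W\in\cH$. Thus $\nabla\heat_th=\Heat_t\xi$, and the first claim follows by letting $t\to0$.

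Let $\xi\in L^1$. We first extend \eqref{eq_weakgrad} to $W\in\cH$ with $|W|\le1$. Take test fields $W_k\to W$ in $\cH$ and a.e., and set
\[
\phi_k\doteq(1-|W_k|^{-1})_+\in W^{1,2}\cap L^\infty,\qquad W_k'\doteq(1-\phi_k)W_k .
\]
Approximating $\phi_k$ by $\heat_s\phi_k$ shows that \eqref{eq_weakgrad} holds for $W'_k$. Moreover $|W_k'|\le1$, $W_k'\to W$ a.e.\ and in $L^2$, and $|\diver W_k'|\le C|\nabla W_k|$. Hence $\diver W_k'\rightharpoonup\diver W$ in $L^2$, and we can pass to the limit.

It follows that $\int\langle\nabla\heat_th,Y\rangle=\int\langle\xi,\Heat_tY\rangle$ for $Y\in L^2\cap L^\infty$. For any $\xi'\in L^1\cap L^2$, the first inequality in \eqref{eq_heat} then gives
\[
\|\nabla\heat_th-\Heat_t\xi'\|_{L^1}\le e^{-Kt}\|\xi-\xi'\|_{L^1}.
\]
Since $\Heat_t\xi'\to\xi'$ in $L^2$ and $\|\xi-\xi'\|_{L^1}$ can be made arbitrarily small, the second claim follows.
\end{proof}

If $V,W\in\cH\cap L^\infty$, approximating one field at a time and using Lemma \ref{lem_weak} gives
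\begin{equation}\label{eq_product}
\langle V,W\rangle\in W^{1,2}(X),\qquad \nabla\langle V,W\rangle=\nabla V(\cdot,W)+\nabla W(\cdot,V).
\end{equation}
Suppose that $u$ has constant Laplacian in an open set $\Omega$, and let $\phi$ be a cut-off as in (F3) supported in $\Omega$. Then $\phi u$ is Lipschitz and lies in $D(\Delta)$, so it is a test function by \eqref{eq_product}. Thus $u$ agrees with a test function near any compact subset of $\Omega$.

Let moreover $\eta\in D(\Delta_H)$ be locally bounded in $\Omega$, and set $\zeta=\eta-\nabla u$. For $0\le\psi\in\Lip_c(\Omega)$ we have $\cE(\nabla u,\psi\zeta)=\int\Delta u\,\diver(\psi\zeta)=0$. So \eqref{eq_bochner} becomes
\begin{equation}\label{eq_local}
\int\psi|\nabla\zeta|^2+\frac12\int\langle\nabla\psi,\nabla|\zeta|^2\rangle\le\int\psi\big(\langle\Delta_H\eta,\zeta\rangle-K|\zeta|^2\big).
\end{equation}

\subsection{The regularity lemma}

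Lemma \ref{lem_reg} is obtained by iterating the following improvement.

\begin{lemma}\label{lem_step}
For each $v>0$ there are $\kappa,\theta\in(0,1/2)$, depending only on $n$ and $v$, with the following property. Let $X$ be a non-collapsed $\RCD(-\kappa,n)$ space with $X\ne B_1(x)$ and $\me(B_r(x))\ge vr^n$ for $r\le1$. Let $\eta\in D(\Delta_H)$ and let $u$ be harmonic in $B_1(x)$, with
\[
|\eta-\nabla u|\le1,\qquad|\Delta_H\eta|\le\kappa\qquad\text{on }B_1(x).
\]
Then there is a harmonic function $\tilde u$ on $B_\theta(x)$ with $|\eta-\nabla\tilde u|\le1/2$ on $B_\theta(x)$.
\end{lemma}

\begin{proof}
Let $\kappa=1/N$, where $N$ is a large integer to be chosen. Write $\zeta=\eta-\nabla u$, $B_r=B_r(x)$, $\rho=\dist(x,\cdot)$, $q=\rho^2/2$ and $s_k=2^{-k}$. The constants $C$ depend only on $n$ and $v$, and not on $N$.

\smallskip
\noindent\textbf{Step 1: choice of the scale.} Let $0\le\beta\le1$ be a smooth function, equal to $1$ on $[s_{N+1},1/2]$, supported in $[s_{N+2},3/4]$, and with $|\beta'(t)|\le C/t$. Put $\psi=\int_\rho^1t^{1-n}\beta(t)\,dt$. Since $\me(B_t)\le Ct^n$, we have $\int\psi\le C$. Viewing $\psi$ as a non-increasing function of $q$, the chain rule and (F3) give
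\[
\boldsymbol\Delta\psi\ge-\big(\kappa\rho^{2-n}\beta(\rho)+\rho^{1-n}\beta'(\rho)\big)\me .
\]
The function in brackets has $L^1$ norm at most $C$, because $\beta'$ is supported in two dyadic intervals. We test this inequality with $1-|\zeta|^2$, which takes values in $[0,1]$, and use \eqref{eq_local}:
\[
\int\psi|\nabla\zeta|^2\le\frac12\int\langle\nabla\psi,\nabla(1-|\zeta|^2)\rangle+2\kappa\int\psi\le C.
\]
As $\psi\ge C^{-1}\sum_{k=2}^{N+1}s_k^{2-n}\mathbf 1_{B_{s_k}}$, and by the monotonicity in (F1),
\[
\sum_{k=2}^{N+1}\left[s_k^{2-n}\int_{B_{s_k}}|\nabla\zeta|^2+\left(\frac{\me(B_{s_{k+1}})}{V_{-\kappa}(s_{k+1})}-\frac{\me(B_{s_k})}{V_{-\kappa}(s_k)}\right)\right]\le C .
\]
All terms are non-negative, so one of the $N$ square brackets is at most $C\kappa$. For this $k$ we multiply the distance by $16/s_k$, and we rescale $\eta$ and $\zeta$ so that their pointwise norms do not change. The bounds on the curvature and on $\Delta_H\eta$ only improve. In the new scale,
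\begin{equation}\label{eq_scale}
|\zeta|\le1\ \text{ on }B_{16},\qquad\int_{B_{16}}|\nabla\zeta|^2\le C\kappa,\qquad\operatorname*{osc}_{t\in[8,16]}\frac{\me(B_t)}{t^n}\le C\kappa .
\end{equation}
Furthermore $\sigma\doteq(n+\kappa)\me-\boldsymbol\Delta q\ge0$ on $B_{16}$. There are points at distance $16$ from $x$, so the Sobolev and Friedrichs inequalities hold in $W^{1,2}_0(B_8)$ with a constant $C$.

\smallskip
\noindent\textbf{Step 2: a function whose Hessian is almost the identity.} Fix a smooth $\omega\ge0$ with $\omega=1$ on $[0,8]$ and $\omega=0$ on $[15,\infty)$. Since $|\nabla\rho|=1$ a.e.,
\[
\sigma(B_8)\le\int\omega(\rho)\,d\sigma\le C\kappa+\int\big(n\omega(\rho)+\rho\,\omega'(\rho)\big)
=C\kappa-\int_8^{16}\big(t^{n+1}\omega'(t)\big)'\,\frac{\me(B_t)}{t^n}\,dt\le C\kappa .
\]
In the last step we used \eqref{eq_scale} and the fact that $(t^{n+1}\omega')'$ has integral zero. Hence the measure $n\me-\boldsymbol\Delta q$ has total variation at most $C\kappa$ on $B_8$.

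Let $b\in q+W^{1,2}_0(B_8)$ solve $\Delta b=n$. By (F2), $|b|\le C$ on $B_8$ and $|\nabla b|\le C$ on $B_4$. For $\varphi\in\Lip_c(B_8)$,
\[
\left|\int\langle\nabla(b-q),\nabla\varphi\rangle\right|=\left|\int\varphi\,d(n\me-\boldsymbol\Delta q)\right|\le C\kappa\|\varphi\|_{L^\infty}.
\]
Letting $\varphi\to b-q$ in $W^{1,2}$, boundedly, we find $\|b-q\|^2_{W^{1,2}(B_8)}\le C\kappa$. Since $|\nabla q|^2=2q$, this implies
\[
\int_{B_8}\big||\nabla b|^2-2b\big|\le C\kappa^{1/2}.
\]
Let $\phi$ be a cut-off as in (F3), equal to $1$ on $B_2$ and supported in $B_3$. By (F1), $|\Hess b-\Id|^2=|\Hess b|^2-n$. Also $n\int\phi=\int b\,\Delta\phi$. Therefore \eqref{eq_local}, applied to the field $\nabla b$, yields
\begin{equation}\label{eq_cone}
\int_{B_2}|\Hess b-\Id|^2\le\frac12\int\Delta\phi\,\big(|\nabla b|^2-2b\big)+C\kappa\le C\kappa^{1/2}.
\end{equation}

\smallskip
\noindent\textbf{Step 3: the primitive.} Set $f=\langle\zeta,\nabla b\rangle$. By \eqref{eq_product}, $\nabla f-\zeta=\nabla\zeta(\cdot,\nabla b)+(\Hess b-\Id)(\cdot,\zeta)$. Thus \eqref{eq_scale} and \eqref{eq_cone} give $\|\nabla f-\zeta\|_{L^2(B_2)}\le C\kappa^{1/4}$.

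Let $u'$ be harmonic in $B_2$ with $z\doteq f-u'\in W^{1,2}_0(B_2)$. By \eqref{eq_pointwise}, \eqref{eq_scale} and the Friedrichs inequality,
\[
\int_{B_2}|\nabla z|^2=\int_{B_2}\langle\nabla f-\zeta,\nabla z\rangle-\int_{B_2}z\diver\zeta\le C\kappa^{1/4}\|\nabla z\|_{L^2(B_2)} .
\]
Hence $\zeta'\doteq\eta-\nabla(u+u')$ satisfies $\|\zeta'\|_{L^2(B_2)}\le C\kappa^{1/4}$. By \eqref{eq_local}, the function $w=|\zeta'|^2+\kappa^2$ satisfies $\Delta w\ge-3w$ weakly in $B_2$. Since $\me(B_2)\ge v$, we deduce from (F2) that $|\zeta'|\le C\kappa^{1/4}$ on $B_1$. We now fix $N$ so that $C\kappa^{1/4}\le1/2$. Going back to the original scale, the lemma holds with $\tilde u=u+u'$ and $\theta=2^{-N-5}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem_reg}]
Let $a(r)$ be the infimum in \eqref{eq_reg}. It is non-decreasing and $a(r)\le1$. Since $\me(X)\ge v$ and $\me(B_r(x))\le Cr^n$, there is $r_1=r_1(n,K,v)\le\kappa$ such that $r_1^2|K|\le\kappa$ and $X\ne B_{r_1}(x)$.

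For $r\le r_1$ choose a harmonic $u$ on $B_r(x)$ with $|\eta-\nabla u|\le A\doteq a(r)+r$. Divide the distance by $r$, and rescale $\eta$ and $u$ so that the pointwise norms of $\eta$ and $\nabla u$ are divided by $A$. The new Hodge Laplacian of $\eta$ is at most $r^2/A\le\kappa$. Lemma \ref{lem_step} then gives
\[
a(\theta r)\le\tfrac12\big(a(r)+r\big).
\]
By induction $a(\theta^jr_1)\le2(3/4)^j$. This proves $a(r)\le Cr^\gamma$ for all $r\le1$, where $\theta^\gamma=3/4$.

Next, let $r\le1/2$, and take $u$ harmonic on $B_{2r}(x)$ such that $\zeta=\eta-\nabla u$ satisfies $|\zeta|\le Cr^\gamma$. In \eqref{eq_local} we use a cut-off $\phi$ as in (F3), equal to $1$ on $B_r(x)$ and supported in $B_{2r}(x)$:
\[
\int_{B_r(x)}|\nabla\zeta|^2\le\frac12\int|\zeta|^2\Delta\phi+\int\phi\big(|\zeta|+|K||\zeta|^2\big)\le Cr^{n-2+2\gamma}.
\]
As $d\eta=d\zeta$, the second estimate in \eqref{eq_reg} follows from \eqref{eq_pointwise}.
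\end{proof}

\subsection{Construction of the cut-off functions}

Fix a smooth $\Upsilon:[0,\infty)\to[0,1]$ with $\Upsilon=1$ on $[0,1/4]$ and $\Upsilon=0$ on $[1/2,\infty)$. We call \emph{frame cut-off} any function of the form
\begin{equation}\label{eq_frame}
\chi=\varphi\,\Upsilon(|G_u-I|),\qquad u\in\Test(X)^n,\quad\varphi\in\Lip_c(X),\quad0\le\varphi\le1 .
\end{equation}
It belongs to $W^{1,2}\cap L^\infty$. On $\{\chi\neq0\}$ the eigenvalues of $G_u$ lie in $[1/2,3/2]$, so by (F1) the fields $\nabla u^a$ form a basis there.

The next lemma is the only place where the absence of boundary is used. Covering the bad set of a splitting map and starting again on the covering balls is a familiar technique, compare \cite{CJN,BNS}. Here the exponent of the covering is supercritical, which makes the iteration elementary.

\begin{lemma}\label{lem_cut}
Let $X$ be without boundary, let $E\subset X$ be compact, and let $E'$ be its closed unit neighbourhood. Suppose that $\Theta\ge0$ satisfies, for some $\gamma\in(0,1)$ and $C_0>0$,
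\begin{equation}\label{eq_morrey}
\int_{B_r(x)}\Theta^2\le C_0\,r^{n-2+2\gamma}\qquad\forall\,x\in E',\ r\le1/2 .
\end{equation}
Then for each $\tau>0$ there are $\varphi_0\in\Lip_c(X)$ with $0\le\varphi_0\le1$, and frame cut-offs $\chi_1,\dots,\chi_k$, such that
\begin{equation}\label{eq_psi}
\psi\doteq(1-\varphi_0)\Big(1-\prod_{i=1}^k(1-\chi_i)\Big)\qquad\text{satisfies}\qquad\int_E(1-\psi)+\int_E|\nabla\psi|\,\Theta\le\tau .
\end{equation}
\end{lemma}

\begin{proof}
Set $\alpha=n-2+\gamma$. By compactness and (F1), $\me(B_r(x))$ is comparable to $r^n$ for $x\in E'$ and $r\le1$. The constants below depend only on $X,E,\gamma,C_0$. By \eqref{eq_morrey} and the Cauchy--Schwarz inequality, for $x\in E'$ and $r\le1/4$,
\begin{equation}\label{eq_cost}
\operatorname{supp}\chi\subset \overline{B_{2r}(x)},\quad\int|\nabla\chi|^2\le Cr^{n-2}\qquad\Longrightarrow\qquad\int|\nabla\chi|\,\Theta\le Cr^\alpha .
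\end{equation}

\smallskip
\noindent\textbf{Step 1: one ball.} Let $B=B_r(x)\subset E'$ with $r\le1/8$, and suppose that $B_{4r}(x)$ carries a $\delta$-splitting map $u$. We modify $u$ outside $B_{3r}(x)$ so that its components become test functions. Let $\chi_B$ be given by \eqref{eq_frame}, where $\varphi$ is $2/r$-Lipschitz, equal to $1$ on $B$ and supported in $B_{2r}(x)$. The function $e=|G_u-I|$ satisfies $|\nabla e|\le C|\Hess u|$ on $B_{3r}(x)$. Hence \eqref{eq_cost} applies to $\chi_B$.

We claim that, if $\delta$ is small enough, $B\cap\{\chi_B<1\}$ is covered up to a null set by countably many balls $B_{r_j}(x_j)$ with
\begin{equation}\label{eq_children}
x_j\in B,\qquad r_j\le r/2,\qquad\sum_jr_j^\alpha\le\tfrac12r^\alpha .
\end{equation}
Indeed, let $y\in B$ be a Lebesgue point of $e$ with $e(y)\ge1/4$. For small $\delta$ we have $\fint_{B_r(y)}e\le C\delta\le1/8$. Telescoping the Poincar\'e inequality over the radii $t_l=2^{1-l}r$ gives
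\[
\frac18\le C\sum_{l\ge0}\Big(t_l^{2-n}\int_{B_{t_l}(y)}|\nabla e|^2\Big)^{1/2}.
\]
Since $\sum_l(t_l/r)^{\gamma/2}$ converges, there is a radius $t\le2r$ for which $t^{2-n}\int_{B_t(y)}|\nabla e|^2\ge C^{-1}(t/r)^\gamma$. This means that $t^\alpha\le Cr^\gamma\int_{B_t(y)}|\nabla e|^2$. Vitali's lemma yields disjoint balls of this kind whose five-fold dilates $B_{r_j}(x_j)$ cover all such points $y$. Then
\[
\sum_jr_j^\alpha\le Cr^\gamma\int_{B_{3r}(x)}|\Hess u|^2\le C\delta\,r^\alpha .
\]
We fix $\delta$ so that $C\delta\le\min\{1/2,2^{-\alpha}\}$, and \eqref{eq_children} follows. Let $\eps$ be associated with this $\delta$ by (F4).

\smallskip
\noindent\textbf{Step 2: iteration.} Let $x_0\in E$ with $\vartheta(x_0)>1-\eps$. By (F4) there is $r_0>0$ such that Step 1 applies to every ball of radius at most $r_0$ centered in $B_{2r_0}(x_0)$. We apply it to $B_{r_0}(x_0)$, then to each of the balls in \eqref{eq_children}, and so on. All centers stay in $B_{2r_0}(x_0)$. The radii of the $m$-th generation satisfy $\sum r_j^\alpha\le2^{-m}r_0^\alpha$. In particular, as $\alpha<n$, the total measure of the $m$-th generation tends to zero. By \eqref{eq_cost}, we obtain countably many frame cut-offs $\chi_i$ such that
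\begin{equation}\label{eq_family}
\sum_i\int|\nabla\chi_i|\,\Theta<\infty,\qquad\text{and the sets $\{\chi_i=1\}$ cover almost all of }B_{r_0}(x_0).
\end{equation}

\smallskip
\noindent\textbf{Step 3: the singular set.} By (F1), the set $S=E\cap\{\vartheta\le1-\eps\}$ is compact and has Hausdorff dimension at most $n-2<\alpha$. Given $\tau'>0$, cover it by finitely many balls $B_{\varrho_j}(y_j)$ with $y_j\in S$, $\varrho_j\le1/4$ and $\sum\varrho_j^\alpha\le\tau'$. Let $\varphi_0$ be the maximum of the functions $\min\{1,(2-\dist(y_j,\cdot)/\varrho_j)_+\}$, with $\varphi_0=0$ if $S$ is empty. By \eqref{eq_cost},
\[
\int\varphi_0+\int|\nabla\varphi_0|\,\Theta\le C\tau' .
\]
The compact set $E\setminus\bigcup_jB_{\varrho_j}(y_j)$ is covered by finitely many balls as in Step 2. Merging their families, we get a sequence $\{\chi_i\}$ that satisfies the summability in \eqref{eq_family}, and such that the sets $\{\chi_i=1\}$ cover almost all of $E\cap\{\varphi_0<1\}$.

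Put $\Lambda_k=1-\prod_{i\le k}(1-\chi_i)$ and $\psi_k=(1-\varphi_0)\Lambda_k$. By locality of the gradient,
\[
|\nabla\psi_k|\le|\nabla\varphi_0|+\mathbf 1_{\{\varphi_0<1,\ \Lambda_k<1\}}\sum_i|\nabla\chi_i| .
\]
The indicator function tends to zero a.e.\ on $E$, and $\psi_k\to1-\varphi_0$ a.e.\ on $E$. By dominated convergence,
\[
\limsup_{k\to\infty}\Big(\int_E(1-\psi_k)+\int_E|\nabla\psi_k|\,\Theta\Big)\le C\tau' .
\]
It suffices to take $\tau'$ small and then $k$ large.
\end{proof}

\subsection{Proof of Theorem \ref{th_main}}

Let $V\in W^{1,2}_C(TX)$. Test functions form an algebra, so \eqref{eq_weak} shows that $\phi V\in W^{1,2}_C(TX)$ for $\phi\in\Test(X)$, with the Leibniz rule. The cut-offs in (F3), with $r=1$, then show that compactly supported fields are dense in $W^{1,2}_C(TX)$. We may thus assume that $V$, and hence $\nabla V$, vanishes outside a compact set $E$.

At this stage we do not know that $|V|$ is a Sobolev function, so we truncate formally. Fix $\Phi_1\in C^\infty_c(\R)$ with $0\le\Phi_1\le1$ and $\Phi_1=1$ near $0$. For $L\ge1$ let $\Phi(s)=\Phi_1(s/L)$, and set
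\[
U\doteq\Phi(|V|^2)V,\qquad T\doteq\Phi(|V|^2)\nabla V+2\Phi'(|V|^2)\,\nabla V(\cdot,V)\otimes V .
\]
Then $U$ is bounded, and $|T|\le C|\nabla V|$ with $C$ independent of $L$.

\smallskip
\noindent\textbf{Step 1:} \emph{for each frame cut-off $\chi$ we have $\chi U\in\cH$ and $\nabla(\chi U)=\nabla\chi\otimes U+\chi T$.}

Let $\chi$ be as in \eqref{eq_frame}, and write $G=G_u$. Define
\[
h^a\doteq\langle V,\nabla u^a\rangle\in L^2,\qquad\xi^a\doteq\nabla V(\cdot,\nabla u^a)+\Hess u^a(\cdot,V)\in L^1 .
\]
The definition \eqref{eq_weak} says precisely that $h^a$ and $\xi^a$ satisfy \eqref{eq_weakgrad}. By Lemma \ref{lem_weak}, $\heat_th^a\to h^a$ in $L^2$ and $\nabla\heat_th^a\to\xi^a$ in $L^1_\loc$.

Write $h=(h^1,\dots,h^n)$. Where $|G-I|\le1/2$ we have $V=\sum_a(G^{-1}h)_a\nabla u^a$ and $|V|^2=\langle G^{-1}h,h\rangle$. Therefore
\begin{equation}\label{eq_expand}
\chi U=\sum_af_a\nabla u^a,\qquad f_a\doteq\varphi F_a(h,G),\qquad F_a(h,G)\doteq\Upsilon(|G-I|)\,\Phi(\langle G^{-1}h,h\rangle)\,(G^{-1}h)_a .
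\end{equation}
Each $F_a$ is a smooth, compactly supported function of a vector and a symmetric matrix. The functions $\varphi F_a(\heat_th,G)$ belong to $W^{1,2}$. Along a sequence $t\to0$ they converge to $f_a$ in $L^2$, and their gradients converge in $L^1$ to
\[
\Xi_a\doteq F_a\nabla\varphi+\varphi\Big(\sum_b\frac{\partial F_a}{\partial h^b}\,\xi^b+\sum_{b,c}\frac{\partial F_a}{\partial G_{bc}}\,\nabla G_{bc}\Big).
\]
Hence $f_a$ and $\Xi_a$ satisfy \eqref{eq_weakgrad}. Where $(h,G)\in\operatorname{supp}F_a$ the field $V$ is bounded, so $\xi^b$ is square integrable on that set. Thus $\Xi_a\in L^2$, and Lemma \ref{lem_weak} gives $f_a\in W^{1,2}\cap L^\infty$ with $\nabla f_a=\Xi_a$. By (F5), $\chi U\in\cH$ and
\[
\nabla(\chi U)=\sum_a\big(\Xi_a\otimes\nabla u^a+f_a\Hess u^a\big).
\]
To identify this tensor, note that \eqref{eq_expand} is an identity of linear algebra, valid for any vector $V$ and any $n$ vectors $\nabla u^a$ in an $n$-dimensional Euclidean space. Fix a point and a direction $Z$. Differentiate the identity at $s=0$ along
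\[
V+s\nabla V(Z,\cdot),\qquad\nabla u^a+s\Hess u^a(Z,\cdot),\qquad\varphi+s\langle\nabla\varphi,Z\rangle .
\]
Its right-hand side gives $\nabla(\chi U)(Z,\cdot)$, and its left-hand side gives $\langle\nabla\chi,Z\rangle U+\chi T(Z,\cdot)$.

\smallskip
\noindent\textbf{Step 2:} \emph{$U\in\cH$ and $\cE(U)\le C\|\nabla V\|^2_{L^2}$, with $C$ independent of $L$.}

Fix $t>0$, and let $\eta=\Heat_{2t}U\in D(\Delta_H)$. We have
\[
\eta=\Heat_t(\Heat_tU),\qquad\Delta_H\eta=\Heat_t(\Delta_H\Heat_tU),\qquad\diver\eta=\heat_t(\diver\Heat_tU),
\]
and the three arguments in brackets are in $L^2$. By \eqref{eq_heat} and the heat kernel bound, $\eta$, $\Delta_H\eta$ and $\diver\eta$ are locally bounded. We apply Lemma \ref{lem_reg} to a multiple of $\eta$ at the points of $E'$, where it holds with a common $v$. It follows that $\Theta\doteq|d\eta|+|\diver\eta|$ satisfies \eqref{eq_morrey} for some $\gamma$ and $C_0$.

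Let $\psi$ be given by Lemma \ref{lem_cut}. Since
\[
\psi U=\sum_{i=1}^k\Big[(1-\varphi_0)\prod_{j<i}(1-\chi_j)\Big]\chi_iU,
\]
Step 1 and the Leibniz rule give $\psi U\in\cH$ and $\nabla(\psi U)=\nabla\psi\otimes U+\psi T$. By \eqref{eq_pointwise} and \eqref{eq_psi},
\[
\int\langle\psi U,\Delta_H\eta\rangle=\cE(\psi U,\eta)\le C(n)\int_E\big(|T|+|U||\nabla\psi|\big)\Theta\le C\|\nabla V\|_{L^2}\,\cE(\eta)^{1/2}+C(n)\|U\|_{L^\infty}\tau .
\]
As $\tau\to0$, the left-hand side tends to $\int\langle U,\Delta_H\eta\rangle=\cE(\Heat_tU)$. Also $\cE(\eta)\le\cE(\Heat_tU)$ by the spectral theorem. We conclude that
\[
\cE(\Heat_tU)\le C\|\nabla V\|_{L^2}^2\qquad\forall\,t>0,
\]
with $C$ independent of $t$ and $L$. Since the form $\cE$ is closed on $\cH$, Step 2 follows by letting $t\to0$.

\smallskip
\noindent\textbf{Step 3: conclusion.} As $L\to\infty$, the fields $U$ converge to $V$ in $L^2$ and remain bounded in $\cH$. Hence $V\in\cH$, which proves $W^{1,2}_C(TX)=H^{1,2}_C(TX)$.

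If $f\in W^{2,2}(X)$, then $\nabla f\in W^{1,2}_C(TX)=\cH$. So $\nabla f$ has divergence in $L^2$, that is, $f\in D(\Delta)$. Together with (F5) this gives
\[
W^{2,2}(X)\subset D(\Delta)\subset H^{2,2}(X)\subset W^{2,2}(X).
\]
Finally, let $\phi_R$ be the cut-off in (F3) for the closed ball of radius $R$ around a fixed point and $r=1$. Then $\phi_Rf\to f$ in $D(\Delta)$ for $f\in\Test(X)$, and $\phi_RW\to W$ in $\cH$ for $W\in\TestV(X)$. This proves the statement on compact supports.\qed

\section{Convergence of the Hodge spectrum on $1$-forms}

In this section $X_i\to X$ are compact non-collapsed $\RCD(K,n)$ spaces converging in the Gromov--Hausdorff sense. By \cite{DPG} their measures converge too. With Theorem \ref{th_main} at hand, the argument follows the scheme of \cite{H17,H18}. We give the details, since the spaces $X_i$ need not be smooth.

\subsection{Compactness of bounded sequences}

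We recall from \cite{GMS,AH} that a sequence bounded in $W^{1,2}(X_i)$ has a subsequence converging strongly in $L^2$. For uniformly bounded functions, strong convergence is preserved by sums and products, and implies the convergence of integrals. The eigenvalues of the Laplacian on functions converge and, along a subsequence, so do orthonormal bases of eigenfunctions.

Let $\cA$ be the space of finite linear combinations of eigenfunctions of $X$. For $f\in\cA$, let $f_i\in\Test(X_i)$ be the corresponding combination on $X_i$. Then, for $f,g\in\cA$, the functions $f_i$, $\Delta f_i$ and $\langle\nabla f_i,\nabla g_i\rangle$ are uniformly bounded. They converge strongly to $f$, $\Delta f$ and $\langle\nabla f,\nabla g\rangle$ \cite{AH}.

Every test function $f$ on $X$ is the limit in $D(\Delta)$ of a sequence in $\cA$ that is bounded in the Lipschitz norm. Indeed, one first replaces $f$ by $\heat_tf$, and then truncates the eigenfunction expansion, using that $\heat_t$ maps $L^2$ boundedly into $\Lip(X)$. Consequently:
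\begin{itemize}
\item[(a)] the fields $h\nabla g$, with $h,g\in\cA$, span a dense subspace of $\cH(X)$;
\item[(b)] it is enough to check \eqref{eq_weak} for $f,g,h\in\cA$.
\end{itemize}

Tensors $T_i$ of rank $m$ on $X_i$, bounded in $L^2$, are said to converge \emph{weakly} to $T$ if
\[
\int h_i\,T_i(\nabla g^1_i,\dots,\nabla g^m_i)\to\int h\,T(\nabla g^1,\dots,\nabla g^m)\qquad\forall\,h,g^1,\dots,g^m\in\cA .
\]
They converge \emph{strongly} if in addition $\|T_i\|_{L^2}\to\|T\|_{L^2}$. Finite sums of tensors $h_i\nabla g_i^1\otimes\dots\otimes\nabla g_i^m$ converge strongly, and their limits are dense in $L^2$. Hence the usual facts on converging Hilbert spaces hold \cite{KS}. Bounded sequences have weakly convergent subsequences, the norm is weakly lower semicontinuous, and the scalar product of a weakly and a strongly convergent sequence converges.

\begin{lemma}\label{lem_compact}
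Let $V_i$ be bounded in $\cH(X_i)$ and in $L^\infty$. Then, along a subsequence, $V_i$ converges strongly to a field $V\in W^{1,2}_C(TX)$, and $\nabla V_i\to\nabla V$ weakly. If $X$ is without boundary, then $V\in\cH(X)$, the sequences $dV_i$ and $\diver V_i$ converge weakly to $dV$ and $\diver V$, and $\cE(V)\le\liminf_i\cE(V_i)$.
\end{lemma}

\begin{proof}
By \eqref{eq_product}, the functions $|V_i|^2$ and $\langle V_i,\nabla g_i\rangle$, $g\in\cA$, are bounded in $W^{1,2}\cap L^\infty$. Passing to a subsequence, $V_i\to V$ and $\nabla V_i\to T$ weakly, and $|V_i|^2\to w$ strongly. The functions $\langle V_i,\nabla g_i\rangle$ are precompact and converge weakly to $\langle V,\nabla g\rangle$, so they converge strongly.

Let $g=(g^1,\dots,g^n)\in\cA^n$ and $p_i=(\langle V_i,\nabla g^a_i\rangle)_a$. Any $n+1$ vectors on $X_i$ are linearly dependent, by (F1). Therefore
\[
(\det G_{g_i})\,|V_i|^2=\langle(\operatorname{adj}G_{g_i})\,p_i,p_i\rangle ,
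\]
and the same identity holds on $X$. In the limit we get $(\det G_g)\,w=(\det G_g)\,|V|^2$. Gradients of elements of $\cA$ generate the $n$-dimensional tangent module of $X$, so countably many sets $\{\det G_g\ne0\}$ cover almost all of $X$. Hence $w=|V|^2$, and $V_i\to V$ strongly.

For $f,f',g,h\in\cA$, the Hessian is characterized by
\begin{align*}
2\int h\Hess g\,(\nabla f,\nabla f')={}&-\int\langle\nabla g,\nabla f\rangle\diver(h\nabla f')-\int\langle\nabla g,\nabla f'\rangle\diver(h\nabla f)\\
&+\int\langle\nabla f,\nabla f'\rangle\diver(h\nabla g),
\end{align*}
and likewise on $X_i$. The right-hand sides converge, so $\Hess g_i\to\Hess g$ weakly. On the other hand $h_iV_i\otimes\nabla f_i\to hV\otimes\nabla f$ strongly, because the relevant scalar products converge strongly. We can thus pass to the limit in \eqref{eq_weak}. By (b), $V\in W^{1,2}_C(TX)$ and $\nabla V=T$.

If $X$ is without boundary, Theorem \ref{th_main} gives $V\in\cH(X)$. Then $dV$ is the antisymmetrization of $\nabla V$, hence the weak limit of $dV_i$. Moreover
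\[
\int h_i\diver V_i=-\int\langle V_i,\nabla h_i\rangle\to-\int\langle V,\nabla h\rangle=\int h\diver V\qquad\forall\,h\in\cA .
\]
The last assertion follows from the lower semicontinuity of the norms.
\end{proof}

\subsection{Proof of Theorem \ref{th_spec} and Corollary \ref{cor_spec}}

By \eqref{eq_heat} and the heat kernel bound, $\Heat_1$ maps the unit ball of $L^2$ into a bounded subset of $\cH\cap L^\infty$. The bounds are uniform along the sequence, since the volumes of unit balls are bounded below. The first part of Lemma \ref{lem_compact}, applied to a constant sequence, shows that $\Heat_1$ is compact. Hence $\Delta_H$ has discrete spectrum on each of our spaces. Moreover, a normalized eigenform with eigenvalue $\lambda$ satisfies
\begin{equation}\label{eq_sup}
\|V\|_{L^\infty}=e^\lambda\|\Heat_1V\|_{L^\infty}\le Ce^\lambda .
\end{equation}

It suffices to prove Theorem \ref{th_spec} along a subsequence of an arbitrary subsequence. Let $W=\sum_lh^l\nabla g^l$ with $h^l,g^l\in\cA$, and put $W_i=\sum_lh^l_i\nabla g^l_i$. Then
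\[
dW_i=\sum_ldh^l_i\wedge dg^l_i,\qquad\diver W_i=\sum_l\big(\langle\nabla h^l_i,\nabla g^l_i\rangle+h^l_i\Delta g^l_i\big).
\]
So $W_i$, $dW_i$ and $\diver W_i$ converge strongly to $W$, $dW$ and $\diver W$. By (a) and the min-max principle,
\[
\limsup_i\lambda_k(X_i)\le\lambda_k(X)\qquad\text{for each }k .
\]

Let $\{V_i^k\}_k$ be an orthonormal basis of eigenforms on $X_i$, with eigenvalues $\lambda_k(X_i)$. By the previous inequality and \eqref{eq_sup}, Lemma \ref{lem_compact} applies for each $k$. After a diagonal extraction, $\lambda_k(X_i)\to\mu_k\le\lambda_k(X)$ and $V_i^k\to V^k\in\cH(X)$ strongly. In particular the $V^k$ are orthonormal. For $W$ as above,
\[
\cE(V^k,W)=\lim_i\cE(V_i^k,W_i)=\lim_i\lambda_k(X_i)\int\langle V_i^k,W_i\rangle=\mu_k\int\langle V^k,W\rangle .
\]
Since $V^k\in\cH(X)$, property (a) shows that $V^k\in D(\Delta_H)$ and $\Delta_HV^k=\mu_kV^k$. Thus $V^1,\dots,V^k$ are orthonormal eigenforms with eigenvalues at most $\mu_k$, which forces $\lambda_k(X)\le\mu_k$.

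Hence $\mu_k=\lambda_k(X)$ for every $k$, and $\{V^k\}$ is a basis. Finally, $\cE(V_i^k)=\lambda_k(X_i)\to\cE(V^k)$. Together with weak convergence, this gives the strong convergence of $dV_i^k$ and $\diver V_i^k$. Theorem \ref{th_spec} is proved.

\medskip
Suppose that Corollary \ref{cor_spec} fails. Then there are $M_i,M_i'$ as in its statement with $\dist_{GH}(M_i,M_i')\to0$ and $|\lambda_k(M_i)-\lambda_k(M_i')|\ge\eps$. By Gromov's compactness theorem, along a subsequence both converge to the same space $X$. It is a non-collapsed $\RCD(K,n)$ space \cite{DPG}, and it is without boundary \cite{CC1}. On a closed manifold $\Delta_H$ is the classical Hodge Laplacian. By Theorem \ref{th_spec}, both $\lambda_k(M_i)$ and $\lambda_k(M_i')$ tend to $\lambda_k(X)$, a contradiction.

On an orientable $3$-manifold, the Hodge star identifies the spectra in degrees $2$ and $3$ with those in degrees $1$ and $0$. Degree $0$ is covered by \cite{CC3}.\qed

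\end{document}
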